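\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Oh}{\mathcal O}
\newcommand{\DSP}{\textsc{Disjoint Shortest Paths}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Lf}{\mathsf L}
\newcommand{\Rt}{\mathsf R}

\title{Disjoint Shortest Paths is Fixed-Parameter Tractable\\ on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \DSP{} problem asks for $k$ vertex-disjoint paths, each of them a shortest path between a prescribed pair of terminals. It is $\mathsf W[1]$-hard in general, and Pilipczuk, Stamoulis, and W\l odarczyk solved it on planar graphs in time $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$. We obtain the same running time on every proper minor-closed class of graphs, with arbitrary positive edge weights. This settles the parameterized complexity of the problem on all classes closed under topological minors. It also shows that \textsc{Disjoint Paths} is fixed-parameter tractable on minor-free acyclic digraphs.
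\end{abstract}

\section{Introduction}

Given a graph and $k$ pairs of distinct terminals $(s_1,t_1),\dots,(s_k,t_k)$, the \textsc{Disjoint Paths} problem asks whether the pairs can be joined by vertex-disjoint paths. Robertson and Seymour~\cite{RS13} proved that it is fixed-parameter tractable in $k$. Their method deletes vertices that a solution can be rerouted to avoid. Since the rerouting ignores lengths, it does not apply to \DSP, where the edges have positive weights and each path has to be a shortest one between its terminals.

This variant was introduced by Eilam-Tzoreff~\cite{ET}, who solved it for $k=2$. Lochet~\cite{Lochet} and Bentert, Nichterlein, Renken, and Zschoche~\cite{BNRZ} gave polynomial-time algorithms for every fixed $k$ and showed $\mathsf W[1]$-hardness. One therefore wants to know which graph classes admit a fixed-parameter algorithm. Pilipczuk, Stamoulis, and W\l odarczyk~\cite{PSW} showed that planar graphs do, with running time $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$.

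\paragraph*{Our contribution.}
We show that it is enough to exclude any fixed minor, and that the dependence on $k$ does not get worse.

\begin{theorem}\label{thm:main}
For every fixed graph $H$, the \DSP{} problem on undirected $H$-minor-free graphs with positive edge weights can be solved deterministically in time $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$.
\end{theorem}

Here $n$ is the size of the input, with weights written in binary. Both hidden constants depend on $H$.

The difficulty lies in the \emph{vortices} of the Graph Minor Structure Theorem. Paths can cross inside a vortex, and they can enter and leave it an unbounded number of times, so a solution no longer has a homotopy type of bounded complexity. For other problems solved by planar methods this obstacle is fatal. For instance, perfect matchings can be counted in polynomial time on every surface, but one vortex makes the count $\#\mathsf P$-hard~\cite{CX,TW}.

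Giving the edge from the $i$-th to the $j$-th vertex of a topological order the weight $j-i$ turns \textsc{Disjoint Paths} on an acyclic digraph into \DSP{} on its underlying graph~\cite{Lochet}. This gives our first consequence.

\begin{corollary}\label{cor:dag}
\textsc{Disjoint Paths} can be solved in time $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$ on acyclic digraphs whose underlying graph excludes a fixed minor.
\end{corollary}

The second consequence is that the range of Theorem~\ref{thm:main} is best possible in the following sense.

\begin{corollary}\label{cor:dich}
Let $\mathcal C$ be a class of graphs closed under topological minors. If $\mathcal C$ excludes a minor, then \DSP{} is fixed-parameter tractable on $\mathcal C$. Otherwise it is $\mathsf W[1]$-hard on $\mathcal C$.
\end{corollary}

\paragraph*{Other related work.}
B\'erczi and Kobayashi~\cite{BK} solved \DSP{} on planar digraphs in time $n^{\Oh(k)}$, building on Schrijver~\cite{Schrijver}. Polynomial-time algorithms for fixed $k$ on all digraphs have recently been found~\cite{Amiri,CQW,LRS}. Zhao and Xiao~\cite{ZX} gave one for the more general problem of minimizing the total length in undirected graphs. In all of these the exponent of $n$ grows with $k$. Chitnis, Thomas, and Wirth~\cite{CTW} proved lower bounds that apply already to $1$-planar graphs. Without length constraints, fixed-parameter algorithms are known for planar digraphs~\cite{CMPP}, and single-exponential ones for undirected graphs on surfaces~\cite{COW}.

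\section{Techniques}

The structure theorem reduces the problem to a graph drawn on a surface with a few vortices. The planar algorithm of~\cite{PSW} guesses the homology class of a solution and then runs Schrijver's algorithm. With vortices there are exponentially many classes, even for fixed $k$. We use dynamic programming instead, over regions bounded by curves that depend on the solution.

Call a curve \emph{known} if both the curve and the way the solution meets it can be computed from $\Oh(k\log k+\log n)$ bits. This budget pays for only a constant number of vertices, so we cannot list the places where $k$ paths cross the curve. Our main structural statement is as follows.
\begin{quote}
Every yes-instance has a solution for which every point of the surface is joined to a vortex by a known curve.
\end{quote}
Such curves cut the surface recursively into regions, each bounded by a constant number of them. There are only $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$ candidates for these regions, which is few enough for dynamic programming.

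To prove the statement, we split the solution into \emph{strands}, its maximal subpaths on the surface. A strand is \emph{shielded} if it cuts off a disc without terminals, either alone or together with another strand of the same path. Such a disc is visited by only a constant number of the $k$ paths. From a shielded strand we escape to a vortex along extreme geodesics. Whenever a geodesic is touched too often, we switch to a strand that touches it, and a distance argument shows that no path is used twice in this way.

Only $\Oh(k)$ strands are not shielded, and we call them \emph{exposed}. We show that their homotopy class can be described by $\Oh(k\log k)$ bits. This step uses a version of the rings of~\cite{PSW}, which we obtain from the balls around one vertex. As in Schrijver's work~\cite{Schrijver}, the ways to draw this class are then the solutions of a 2-CNF formula. We compute one of them, ignoring the vortices and the shielded strands, and move the exposed strands as close to it as these obstacles allow. Every remaining deviation is forced by a chain of implications that starts at an obstacle. The chain can be recomputed from its two ends, however many paths it crosses, and so it is a known curve. Such chains play the role of the Voronoi separators of Marx and Pilipczuk~\cite{MP}.

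\paragraph*{Organization of the proof.}
Section~\ref{sec:prelim} recasts the problem as a constraint system on a surface and states the structural result as Proposition~\ref{prop:known}. Section~\ref{sec:rings} constructs the rings. Shielded strands are treated in Section~\ref{sec:shielded} and exposed strands in Section~\ref{sec:exposed}, which completes the proof of the proposition. Section~\ref{sec:dp} contains the algorithm.

\section{Preliminaries}\label{sec:prelim}

We assume $k\ge2$. The $\Oh$-notation hides factors depending on $H$, or on the constant $h$ introduced below.

\paragraph*{Geodesics.}
A \emph{geodesic} is a shortest path between its ends. We write $d$ for the distance in $G$, and $I(u,v)$ for the set of vertices on geodesics from $u$ to $v$.

\begin{observation}\label{obs:geo}
Let $P$ be a geodesic with an end $s$, and let $u,v\in V(P)$. Replacing $P[u,v]$ by any geodesic from $u$ to $v$ gives a geodesic. Hence $d(s,x)$ lies strictly between $d(s,u)$ and $d(s,v)$ for all $x\in I(u,v)\setminus\{u,v\}$, and $I(u,v)\cap V(P)=V(P[u,v])$. In particular, two geodesics visit their common vertices in the same or in the opposite order.
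\end{observation}

Let $D_i$ be the acyclic digraph formed by the edges of all geodesics from $s_i$ to $t_i$, directed towards $t_i$. A \emph{solution} is a family $\mathcal P=(P_1,\dots,P_k)$ of disjoint paths in which $P_i$ is a directed path of $D_i$ from $s_i$ to $t_i$. We call $i$ the \emph{color} of $P_i$. We may assume that every pair of terminals is connected.

\paragraph*{Surfaces.}
We use the following standard facts about a surface of Euler genus $\Oh(1)$ with $\Oh(k)$ punctures~\cite{Epstein,FM}. Disjoint non-contractible simple closed curves fall into $\Oh(k)$ homotopy classes. Disjoint arcs between punctures, none of which bounds a puncture-free monogon, fall into $\Oh(k)$ isotopy classes. If there are at least three punctures, the arcs of one class lie side by side: any two bound a puncture-free bigon, and one such bigon contains all the other arcs. Finally, consider two systems of disjoint arcs that end at different punctures. Bigons between them can be removed by an isotopy, and then every pair of arcs has the least number of crossings that homotopy allows.

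\paragraph*{Short descriptions.}
An object has a \emph{short description} if a fixed polynomial-time algorithm outputs it when given the instance and suitable advice of $\Oh(k\log k+\log n)$ bits. Trying all advice strings produces a list of $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$ candidates that contains every such object.

\subsection{The structure theorem and framed instances}

A \emph{vortex} is a sequence $W_1,\dots,W_m$ of edge-disjoint graphs, called \emph{pieces}, together with distinct \emph{ports} $p_j\in V(W_j)$, such that every vertex lies in consecutive pieces. A \emph{near-embedding} of $G$ presents it as the edge-disjoint union of a graph $G_0$ and at most $h$ vertex-disjoint vortices, each meeting $G_0$ exactly in its ports. The graph $G_0$ is drawn in a closed connected surface $\Sigma$ of Euler genus at most $h$. The ports of each vortex lie, in their order, on the boundary of a closed disc that is otherwise disjoint from $G_0$, and these discs are disjoint.

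We use the structure theorem of Robertson and Seymour~\cite{RS16} in the form given in~\cite[Theorem~4]{DKMW}. For its computation see~\cite{DHK,GKR}. The \emph{torso} of a node of a tree decomposition is the graph induced by its bag, with every intersection with a neighboring bag turned into a clique.

\begin{theorem}\label{thm:structure}
For every $H$ there are a constant $h$ and a polynomial-time algorithm that, given an $H$-minor-free graph, computes a rooted tree decomposition with bags $V_x$, and for every node $x$ a set $A_x\subseteq V_x$ of at most $h$ \emph{apices} and a near-embedding of the torso minus $A_x$ whose pieces have at most $h$ vertices. For every child $y$ of $x$ we have $V_x\cap V_y\subseteq A_y$, and the set $(V_x\cap V_y)\setminus A_x$ has at most three vertices or lies in one piece of the near-embedding at $x$.
\end{theorem}

\begin{definition}
An instance is \emph{framed} if it comes with a near-embedding that has the following two properties.
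\begin{enumerate}[(F1),nosep]
\item Every piece $W$ has a set $\partial W$ of at most $h$ vertices, containing all its ports, all its terminals, and all vertices that it shares with other pieces.
\item Feasibility of requests can be tested in polynomial time. A \emph{request} in $W$ is a set of triples $(i,x,y)$ with $x,y\in\partial W$ whose pairs $xy$ form a union of disjoint paths in which terminals have degree at most one. It is \emph{feasible} if $W$ contains, for each triple, a directed path of $D_i$ from $x$ to $y$, such that these paths are internally disjoint from each other and from $\partial W$.
\end{enumerate}
\end{definition}

Until Section~\ref{sec:wrap} we work with a framed instance. A terminal that lies in no piece is a \emph{surface terminal}. If there is no vortex, we add one consisting of a new vertex. We also add vertices and edges to $G_0$, the edges being so heavy that no $D_i$ changes. In this way we may assume that $G_0$ is connected and all its faces are discs, that each vortex has a face of its own, and that each surface terminal has an incident face of its own.

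Place a new vertex, called a \emph{hub}, in each of these faces. Join a vortex hub to the ports of its vortex, and a terminal hub to its terminal. We call the new edges \emph{stubs}. Let $J$ be the embedded graph obtained by adding the hubs and stubs to $G_0$ and subdividing every edge of $G_0$ once.

A \emph{strand} of a solution is a maximal subpath of some $P_i$ that lies in $G_0$ and has at least one edge. It inherits the color and direction of $P_i$, and it is a geodesic of both $G$ and $G_0$. Its ends are ports or surface terminals. When we regard a strand as a curve, we extend it by the stubs at its ends. Strands are then disjoint arcs between hubs.

\subsection{Codes}

The \emph{radial graph} $R$ has the vertices and faces of $J$ as its \emph{nodes}, and the corners of $J$ as its edges. A corner is the angle between two consecutive edges at a vertex, and it joins this vertex to the face that contains the angle. The faces of $R$ correspond to the edges of $J$. Fix a local orientation at every vertex of $J$.

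A \emph{code} assigns a value to every corner. At a vertex that is not a hub, the values are $0$, $(i,\Lf)$, and $(i,\Rt)$. The last two say that the vertex is reserved for color $i$ and that the corner lies to the left, or to the right, of the path. At the hub of a vortex $W_1,\dots,W_m$, the corner between the $j$-th and the next stub carries a \emph{state}. The state gives every vertex of $V(W_j)\cap V(W_{j+1})$ an \emph{owner} in $\{0,\dots,k\}$ and an \emph{excess} in $\{-1,0,1\}$. For $j=m$, and at terminal hubs, the state is empty.

Look along an edge $e$ of $J$ from an end $u$ that is not a hub. The edge is \emph{idle at $u$} if the two corners next to it have the same value. It \emph{leaves $u$ with color $i$} if the left corner has value $(i,\Lf)$ and the right one $(i,\Rt)$, and it \emph{enters $u$ with color $i$} if these values are exchanged. A code is \emph{valid} if one of these three cases applies at all such ends and each edge of $J$ satisfies its constraint below.
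\begin{itemize}
\item An edge that is not a stub is idle at both ends, or it leaves one end and enters the other with the same color $i$, in a direction allowed by $D_i$. If it is idle at a subdivision vertex, then the corners there have value $0$.
\item The stub of a surface terminal $s_i$ enters $s_i$ with color $i$. The stub of a surface terminal $t_i$ leaves $t_i$ with color $i$.
\item For the stub of a port $p_j$, there are owners for the vertices of $\partial W_j$ and a feasible request in $W_j$ with the following properties. The owners agree with the two states next to the stub, with the color (or $0$) at the two corners at $p_j$, and with the colors of the terminals. Both ends of a triple of color $i$ have owner $i$. For each $x\in\partial W_j$, take its excess in the earlier state (or $0$ if it has none), add the number of triples ending at $x$, and subtract the number starting at $x$. If $x=p_j$, also add $1$ if the stub leaves $p_j$ and subtract $1$ if it enters $p_j$. The result is the excess of $x$ in the later state if it has one. Otherwise the result is $-1$ for a terminal $s_i$, $+1$ for a terminal $t_i$, and $0$ for any other vertex.
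\end{itemize}
Each constraint involves only the corners on one face of $R$, and it can be checked in polynomial time.

\begin{lemma}\label{lem:code}
A framed instance has a solution if and only if it has a valid code.
\end{lemma}
\begin{proof}
Given a solution, record the sides of each strand at its vertices. Give all corners the value $(i,\Lf)$ at a port that lies on $P_i$ but on no strand, and the value $0$ at unused vertices. In the $j$-th state, record the inflow minus the outflow along the first $j$ pieces and along the edges of $G_0$ at the first $j$ ports. This code is valid.

Conversely, in a valid code all corners at a vertex have the same color or are all $0$, and entering and leaving edges alternate around it. So the edges of color $i$ in $G_0$, together with the paths that realize the requests, form an integral flow of value one from $s_i$ to $t_i$ in $D_i$. As $D_i$ is acyclic, this flow is a path. No vertex is used by two colors.
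\end{proof}

A walk in $R$ is \emph{known} for a code if the walk, together with the values of its corners, has a short description. A single corner is known. So are subwalks of known walks and concatenations of $\Oh(1)$ known walks.

\begin{proposition}\label{prop:known}
If a framed instance has a solution, then it has a valid code for which every node of $R$ is joined to a vortex hub by a known walk.
\end{proposition}

\section{Rings}\label{sec:rings}

Let $S$ be $\Sigma$ with a small open disc removed around every hub, so that $|\chi(S)|=\Oh(k)$. Homotopies are taken in $S$. Fix a vertex $r$ of $G_0$, let $\phi$ be the distance from $r$ in $G_0$, and number the vertices of $G_0$ as $1,2,\dots$ in order of nondecreasing $\phi$. Fix a shortest-path tree of $G_0$ rooted at $r$, and call its paths from $r$ \emph{root paths}.

A path of $G_0$ from $x$ to $y$ is \emph{monotone} if its length is $\phi(y)-\phi(x)$. If there is one, we say that $x$ \emph{reaches} $y$, and then every geodesic of $G_0$ from $x$ to $y$ is monotone. The pair $(x,y)$ is \emph{flexible} if it is joined by two non-homotopic monotone paths. This can be tested in polynomial time by propagating words of the free group $\pi_1(S)$ along the monotone edges. A monotone path is \emph{rigid} if its ends do not form a flexible pair. Subpaths of rigid paths are rigid.

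\subsection{Finding the rings}

Our rings are annuli with a lower and an upper boundary curve. A \emph{crossing} of a ring is a monotone path that enters it through the lower curve on its first edge and leaves it through the upper curve on its last edge.

\begin{lemma}\label{lem:rings}
In polynomial time one can compute $k^{\Oh(1)}$ pairwise disjoint annuli in $S$ with non-contractible cores, called \emph{rings}, with the following properties.
\begin{enumerate}[(a),nosep]
\item The boundary curves avoid the vertices. An edge crosses each of them at most once. A monotone path crosses each of them at most once, and then upwards. No stub meets a ring.
\item In every solution, each path $P_i$ either avoids a given ring or meets it in a single crossing, traversed in one of the two directions.
\item On every root path, the vertices outside the rings are covered by $\Oh(k^2)$ rigid subpaths.
\end{enumerate}
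\end{lemma}
\begin{proof}
Let $N_l$ be a thin closed neighborhood of the connected graph induced in $G_0$ by the vertices $1,\dots,l$, with $N_l$ in the interior of $N_{l+1}$. Let $S_l$ be $N_l$ together with the components of $S\setminus N_l$ that are discs. We call these discs \emph{filled}. The surfaces $S_l$ increase with $l$, and for $a<b$ no component of $S_b\setminus S_a$ or of $S\setminus S_b$ is a disc. Hence $\chi(S)\le\chi(S_b)\le\chi(S_a)\le1$, and $S_l$ has $\Oh(k)$ boundary curves.

If $\chi(S_a)=\chi(S_b)$, then the components of $S_b\setminus S_a$ are annuli and M\"obius bands. So $S_b$ has at most as many boundary curves as $S_a$, with equality only if every component is an annulus joining $\partial S_a$ to $\partial S_b$. The indices therefore split into $\Oh(k^2)$ intervals on which both quantities are constant. Fix such an interval $[a,b]$ and an annulus $\mathcal A$ of $S_b\setminus S_a$. For $a\le l\le b$ it contains one curve $\gamma_l$ of $\partial S_l$. We regard $\gamma_a$ as its bottom.

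A \emph{chain} consists of four flexible pairs $(x_j,y_j)$ that lie in this order on a monotone path in $\mathcal A$, with $y_j<x_{j+1}$ and $y_4\le b$. Two non-homotopic monotone paths from $x_j$ to $y_j$ stay in $\mathcal A$. Their union contains a non-contractible cycle $C_j$, which separates the two ends of $\mathcal A$. The vertex $x_j$ reaches every vertex of $C_j$, and every vertex of $C_j$ reaches $y_j$. The cycle lies below $\gamma_l$ if $y_j\le l$. It lies above $\gamma_l$ if $x_j>l$, because it then avoids $N_l$ and cannot lie in a filled disc. We say that the chain \emph{straddles} $l$ if $y_2\le l<x_3$.

Let $l$ and $l'$ be the least and the greatest index straddled by a chain in $\mathcal A$. If they exist and $l<l'$, declare the part of $\mathcal A$ between $\gamma_l$ and $\gamma_{l'}$ a ring. Let $C_1,\dots,C_4$ and $C'_1,\dots,C'_4$ come from chains that straddle $l$ and $l'$. The ring lies between $C_2$ and $C_3'$. A stub cannot cross these cycles and ends outside $\mathcal A$, so it avoids the ring. The rest of (a) holds because $\gamma_l\subseteq\partial N_l$.

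For (b), take a point of a strand in the ring and follow the strand in both directions until it first meets $C_1\cup C_4'$, say in $u$ and $u'$. Suppose both lie on $C_1$. Between them the strand visits a vertex $z$ of $C_2$, so this part has length at least $2\phi(z)-\phi(u)-\phi(u')$. Since $\phi(y_1)<\phi(z)$, the walk from $u$ to $u'$ through $y_1$ is shorter, a contradiction. Symmetrically, $u$ and $u'$ do not both lie on $C_4'$. So let $u\in C_1$ and $u'\in C_4'$. The root path of $x_4'$ stays in $S_b$ and thus meets $C_2$. Hence $u$ reaches $x_2$, which reaches $x_4'$, which reaches $u'$. It follows that the strand is monotone between $u$ and $u'$, and that $x_2\in I(u,u')\setminus\{u,u'\}$. Two different subpaths of $P_i$ found in this way would be internally disjoint, and $d(s_i,x_2)$ would lie strictly inside the range of distances of both. By Observation~\ref{obs:geo} this is impossible.

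For (c), note that a monotone path in a filled disc is rigid. A monotone path in $\mathcal A$ with vertices in $(a,b]$ and without a chain is covered by seven rigid paths. Indeed, its shortest flexible prefix is a rigid path plus one vertex, and such a prefix can be removed at most three times. Now consider the part of a root path with vertices in $(a,b]$. It lies in a filled disc of $S_a$ or in one annulus $\mathcal A$. In the second case, suppose that it contains a chain, so that $l$ and $l'$ exist. Its parts with vertices in $(a,l]$ and in $(l',b]$ contain no chain, by the choice of $l$ and $l'$. Its part with vertices in $(l,l']$ lies in the ring or in a filled disc of $S_l$. So each interval $[a,b]$ contributes $\Oh(1)$ rigid paths.
\end{proof}

\subsection{Unwinding a solution}

Consider $q\ge1$ crossings of a ring that are disjoint inside it. The universal cover of the ring is a strip, which the lifts of the edges of $G_0$ cut into cells. The \emph{height} of the family is the integer function $g$ on the cells that grows by one whenever a lifted crossing is passed from left to right. It is defined up to an additive constant and has three properties.
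\begin{enumerate}[(i),nosep]
\item Translation by one period adds $q$ to $g$.
\item Across an edge, $g$ is constant, or the edge is monotone and $g$ grows by one from left to right.
\item The values of $g$ around a vertex differ by at most one.
\end{enumerate}
Conversely, let $g$ satisfy (i)--(iii). The edges where $g$ passes from $j$ to $j+1$ form a flow of value one across the strip in an acyclic digraph, hence a path. By (i) and (iii), the paths for $q$ consecutive values of $j$ project to disjoint crossings. Properties (i)--(iii) are preserved by adding constants and by taking pointwise minima and maxima.

For every ring and every $q$, compute by a maximum flow a \emph{reference family} of $q$ disjoint crossings, if there is one. A solution is \emph{unwound} if the following holds in every ring that it crosses $q\ge1$ times: for suitable additive constants, its height differs from that of the reference family by at most $3q$ on both boundary lines. The next lemma is a variant of~\cite[Lemma~4.8]{CMPP}.

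\begin{lemma}\label{lem:unwind}
If there is a solution, then there is an unwound one.
\end{lemma}
\begin{proof}
We treat each ring separately. Let $g$ be the height of the solution and $g'$ that of the reference family. Along a boundary line both are nondecreasing and gain $q$ per period, so $g-g'$ varies by at most $q$ there. Name the two lines and normalize so that $g-g'$ has minimum $0$ on the first line and minimum $m\ge0$ on the second. If $m<q$, we are done. Otherwise put $b=\lfloor m/q\rfloor-1$ and
\[
g''=\min\bigl(g,\ \max(g'+q,\ g-qb)\bigr).
\]
Then $g''=g$ on the first line and $g''=g-qb$ on the second, and $|g''-g'|\le3q$ on both. The crossings defined by $g''$ therefore have the same first and last edges as the old ones, paired in the same way. Being monotone, they also have the same lengths. A ring contains no port and no terminal, so exchanging the crossings gives a solution.
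\end{proof}

\section{Shielded strands}\label{sec:shielded}

\subsection{Zones}

For every terminal in a vortex, choose one piece $W_j$ that contains it and put a \emph{mark} in a face of $J$ next to the stub of $p_j$. Fix a solution.

\begin{definition}
A \emph{zone} is an open disc in $\Sigma$ that contains no hub and no mark and is a monogon bounded by one strand or a bigon bounded by two strands. A strand is \emph{shielded} if it bounds a zone alone or together with another strand of the same color. Otherwise it is \emph{exposed}.
\end{definition}

The corners of a zone are at vortex hubs, since a terminal hub has only one stub. In particular, no surface terminal lies in a zone or on its boundary.

\begin{lemma}\label{lem:zone}
At most $\mu=8h+2$ paths of the solution have an edge of $G_0$ inside a given zone.
\end{lemma}
\begin{proof}
The stubs inside the zone form at most two cyclic intervals at hubs, so their indices form at most four intervals. Let $F$ consist of the edges of $G_0$ in the zone and the pieces with these indices. Let $X$ be the union of the sets $\partial W_j$ over the at most eight ends $j$ of the intervals.

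Consider a vertex of $F$ that is neither in $X$ nor on a bounding strand. If it is in $G_0$, then it lies in the zone, and so do its edges in $G_0$ and its stub, if it has one. If it is in a piece, then all pieces containing it belong to one of the intervals. So all its edges are in $F$. It is not a terminal, since the zone contains no mark and no surface terminal. A path of the solution with an edge in $F$ must reach its terminals, so it meets $X$ or a bounding strand. The bound follows from $|X|\le8h$.
\end{proof}

\begin{lemma}\label{lem:few}
There are $\Oh(k)$ exposed strands. No shielded strand meets a ring.
\end{lemma}
\begin{proof}
Puncture $\Sigma$ at the hubs and marks. The exposed strands fall into $\Oh(k)$ isotopy classes. Those in one class have distinct colors, and all but two of them lie in one zone. By Lemma~\ref{lem:zone}, a class has at most $\mu+2$ of them.

The boundary of a zone crosses a boundary curve of a ring an even number of times. If it has only one color, then it crosses that curve at most once by Lemma~\ref{lem:rings}(b). So it avoids the ring.
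\end{proof}

\subsection{Escaping from a shielded strand}

\begin{lemma}\label{lem:escape}
Consider a valid code and the solution that it encodes. Every vertex of $G_0$ on a shielded strand is joined to a vortex hub by a known walk.
\end{lemma}
\begin{proof}
A \emph{probe} $(A,\Delta,u,c)$ consists of a strand $A$, a zone $\Delta$ bounded by $A$ and possibly by a second strand $A^+$, a vertex $u$ of $A$ in $G_0$, and an end $c$ of $A$ in $G_0$, such that $I(u,c)$ is disjoint from $A^+$. By Observation~\ref{obs:geo}, every vertex of $G_0$ on a shielded strand is the vertex $u$ of a probe.

\emph{The extreme geodesic.}
Traverse $A$ towards $c$, and let $e_0$ be the edge or stub by which it arrives at $u$. Call an edge of $G_0$ \emph{eligible at $x$} if it starts a geodesic of $G_0$ from $x$ to $c$. We grow a geodesic $Q$ from $u$ to $c$. Having arrived at $x\neq c$, scan the edges around $x$, starting from the edge of arrival and turning to the side of $\Delta$, and leave by the first eligible one. The side is carried along $Q$. At $c$, scan up to the stub. The edges passed over in these scans are \emph{skipped}. The path $Q$ can be computed from $u$, $e_0$, the side, and $c$.

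We claim that the curve obtained from $A$ by replacing $A[u,c]$ with $Q$ bounds, together with $A^+$ if it exists, a disc $\Delta'\subseteq\Delta$ on the scanned side. Suppose inductively that this holds for some geodesic $Q'$ from $u$ to $c$ that agrees with $Q$ up to $x$. Initially $Q'=A[u,c]$. The scan at $x$ sweeps through the current disc and stops at the next edge of $Q'$ at the latest. If it stops earlier, continue from the chosen edge along any geodesic to $c$ until the boundary of the disc is met. This does not happen on $A^+$, by the definition of a probe. As the distance to $c$ decreases, it happens at a later vertex of $Q'$. Rerouting $Q'$ along this path shrinks the disc and extends the agreement with $Q$. This proves the claim. All skipped edges lie in $\Delta'$.

Every strand contains at most two skipped edges, each skipped once. To see this, let $A'$ be a strand inside $\Delta$, and consider a subpath of $A'$ between two consecutive visits to $Q$. If it contains a skipped edge, then it lies in $\Delta'$. It is a geodesic, so its edge at the end that comes first on $Q$ is eligible there. This edge would have been chosen before the edge of $Q$, a contradiction. So only the edge of $A'$ before its first visit to $Q$ and the edge after its last visit can be skipped.

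\emph{The walk.}
Start at $u$, enter the face next to $e_0$ on the scanned side, and pass through the skipped edges in order, each at its subdivision vertex. Stop on reaching a face incident with a vortex hub, or as soon as three edges of one path $P_j$ have been passed. The first event happens before any stub would be passed, and at the stub of $c$ at the latest. By Lemma~\ref{lem:zone} the walk passes at most $2\mu+1$ edges of the solution. These edges, with their colors and directions, determine the code at all subdivision vertices of the walk. So the walk is known. In the first event we add one corner and are done.

In the second event, the three edges do not lie on a single strand. So $P_j$ has a strand $A'$ inside $\Delta$ with an edge skipped at a vertex $u'\in V(Q)$ during the walk, and $P_j$ has a vertex $u''\in V(Q)$ on another strand. The subpath $P_j[u',u'']$ contains an end $c'$ of $A'$. It is a geodesic between two vertices of $Q$, and therefore
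\[
I(u',c')\subseteq I(u,c).
\]
If both ends of $A'$ are at the same corner of $\Delta$, let $\Delta''\subset\Delta$ be the monogon bounded by $A'$. Otherwise let $\Delta''\subset\Delta$ be the bigon between $A'$ and $A^+$. Then $(A',\Delta'',u',c')$ is a probe. We follow the walk up to the edge skipped at $u'$, step to $u'$, and continue with the new probe.

\emph{Termination.}
The strands of successive probes are distinct, since each lies inside the previous zone. The sets $I(u,c)$ decrease, so the vertex $u'$ of any later probe lies in the set $I(u,c)$ of any earlier one. If their strands had the same color, Observation~\ref{obs:geo} would put $u'$ on $A[u,c]$, which is impossible. So all colors are distinct, and Lemma~\ref{lem:zone} for the first zone shows that there are at most $\mu+1$ probes. The concatenation of their walks is known.
\end{proof}

\section{Exposed strands}\label{sec:exposed}

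Fix an unwound solution and its code $\kappa$ from Lemma~\ref{lem:code}. Let $\Gamma$ be the free group on the colors $1,\dots,k$, and let $\iota$ be its automorphism that inverts every generator. Let $T$ be the Cayley tree of $\Gamma$, with every edge $\{x,xi\}$ subdivided by a \emph{midpoint}.

Let $R_0$ be $R$ without the hubs. It is connected. Orient the universal cover $\widetilde S$ of $S$. Choose a base point $o$ close to $r$ in a face of $J$, and a lift $\tilde o$. The lifts of the exposed strands define a map $\psi$ from the lifted nodes of $R_0$ to $T$. To evaluate it at a face, walk there from $\tilde o$, starting with the identity and multiplying on the right by $i$ or $i^{-1}$ whenever a lift of color $i$ is crossed from left to right or from right to left. A vertex on a lifted exposed strand is sent to the midpoint between the values on its two sides. Any other vertex gets the common value of its incident faces.

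For every deck transformation $\delta$ we have $\psi\circ\delta=\rho(\delta)\circ\psi$, where $\rho(\delta)$ is the automorphism of $T$ given by $y\mapsto\psi(\delta\tilde o)\,y$ if $\delta$ preserves the orientation and by $y\mapsto\psi(\delta\tilde o)\,\iota(y)$ otherwise. We call the homomorphism $\rho$ the \emph{monodromy}. Choose one lift of every node of $R_0$, including the face that contains $\tilde o$, and write $\psi(\alpha)$ for the value at the chosen lift of $\alpha$. Each corner then compares the values of its two nodes through one automorphism $\rho(\delta)$. We represent $\rho$ by the list of these automorphisms.

\subsection{Describing the monodromy}

\begin{lemma}\label{lem:mono}
For every vertex $v$ of $G_0$ outside the rings, $\rho$ and $\psi(v)$ have a short description.
\end{lemma}
\begin{proof}
Take a spanning forest of the dual of $G_0$ that crosses no edge of the shortest-path tree and has exactly one face with a hub in each component. The edges of $G_0$ that are neither in the tree nor crossed by the forest number $m=1-\chi(S)=\Oh(k)$. Their fundamental loops can be drawn as simple loops $\omega_1,\dots,\omega_m$ at $o$ that are otherwise disjoint. Each closely follows two root paths and one more edge. The loops generate $\pi_1(S)$ and cut $\Sigma$ into discs with one hub each. Add a further disjoint curve $\omega_0$ that follows the root path of $v$ from $o$ to a point $o'$ in a face next to $v$.

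\emph{Twisting the curves.}
The advice gives $v$ and the number $q\le k$ of strands that cross each ring. A strand crosses homotopic closed curves equally often modulo two. By Lemma~\ref{lem:rings}(b), rings with homotopic cores therefore have the same $q$. So these numbers take $\Oh(k\log k)$ bits.

Each $\omega_j$ meets a ring in $\Oh(1)$ subcurves. For $q\ge1$, let the \emph{drift} of a subcurve be the change in the height of the reference family along a lift of it. A subcurve that returns to the same boundary curve is simple, so its drift is at most $q$ in absolute value. The subcurves that traverse the ring, directed upwards, are disjoint, so their drifts differ by at most $2q$. A Dehn twist changes all of the latter by $q$. We can thus compute a homeomorphism $\eta$, a power of a Dehn twist in each ring, after which all drifts are $\Oh(q)$. Since the solution is unwound, its own height also changes by $\Oh(q)$ along each twisted subcurve. So such a subcurve is homotopic within its ring to one that crosses each strand $\Oh(1)$ times.

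\emph{Counting crossings.}
By Lemma~\ref{lem:rings}(c), the remainder of $\eta(\omega_j)$ consists of $k^{\Oh(1)}$ parts, each following a rigid path or a portion of one edge. Let $Q$ be one of these rigid paths and let $A$ be a strand. They visit their common vertices in the same or in the opposite order. Between two consecutive common vertices they are homotopic, so they coincide there or bound a disc in $S$. The rest of $A$ runs from the boundary of such a disc to hubs without meeting that boundary again, and so it stays outside. Hence these discs have disjoint interiors, and at most two of them contain $o$ or $o'$. Sliding $Q$ across the others, we make it follow $A$ along at most three stretches, so that it crosses $A$ only $\Oh(1)$ times.

Thus, in $S\setminus\{o,o'\}$, each $\eta(\omega_j)$ is homotopic to a curve that crosses a given strand $k^{\Oh(1)}$ times. Remove all bigons between these curves and the exposed strands by an isotopy of the strands that fixes $o$ and $o'$. By Lemma~\ref{lem:few}, only $k^{\Oh(1)}$ crossings remain in total.

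\emph{Encoding the strands.}
We use a bracket encoding, as in~\cite{PSW}. Cut $\Sigma$ along the curves $\eta(\omega_j)$. This gives polygons with one hub each and $\Oh(k)$ sides in total. A strand that crosses no curve can be ignored. The others are cut into segments from a side to a hub, and into chords. A chord cuts off a part of its polygon without the hub. Write an opening and a closing bracket at the beginning and the end of the boundary interval of this part, and write a dot at the end of every segment to the hub.

There are no bigons, and segments do not cross chords. So, on one side of a polygon, an opening bracket can be followed only by an opening bracket, and a closing bracket can be preceded only by a closing bracket. Each side therefore reads closing brackets, then dots, then opening brackets. It is described by three numbers of size $k^{\Oh(1)}$. These numbers determine the strands up to isotopy. We add the color and direction of each of the $\Oh(k)$ strands. In total this takes $\Oh(k\log k)$ bits.

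We can now read off the word of $\Gamma$ along each $\eta(\omega_j)$. The loops give $\rho$. The curve $\eta(\omega_0)$ gives $\psi$ at a lift of a face next to $v$, and $\Oh(\log k)$ more bits give $\psi(v)$. All curves and words involved have polynomial length.
\end{proof}

\subsection{Admissible maps}

A map $\psi'$ from the lifted nodes of $R_0$ to $T$ is \emph{admissible} if it has monodromy $\rho$ and satisfies the following conditions.
\begin{enumerate}[({A}1),nosep]
\item Faces are sent to elements of $\Gamma$, and the face containing $\tilde o$ is sent to the identity.
\item For every lifted corner between a vertex $v$ and a face $f$, either $\psi'(v)=\psi'(f)$, or $\psi'(v)$ is the midpoint of some $\{x,xi\}$ and $\psi'(f)$ is $x$ or $xi$. We give the corner the value $0$, $(i,\Lf)$, or $(i,\Rt)$, respectively.
\item If $v$ subdivides an edge $e$ of $G_0$ and the corner has color $i$, then $D_i$ contains an orientation of $e$ that has $f$ on the side named by the value.
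\end{enumerate}
The map $\psi$ is admissible. Sides are meant in the orientation of $\widetilde S$. After converting them to the local orientations, the value of a corner does not depend on its lift, because $\iota$ exchanges left and right.

These values satisfy the constraint of every edge of $J$ that is not a stub. Indeed, if the faces on the two sides of a lifted edge have the same image, then the edge is idle at both ends, and (A3) forces the value $0$ at its subdivision vertex. Otherwise both ends of the edge are sent to the midpoint between the two images. Then the edge leaves one end and enters the other with the same color, in a direction permitted by (A3).

We now write admissibility as a 2-CNF formula, in the spirit of~\cite{Schrijver}. A \emph{half-tree} is a component of $T$ minus an edge. A \emph{literal at $\alpha$} is a statement ``$\psi'(\alpha)\in Y$'' for a half-tree $Y$. Its negation is again a literal. The clauses forbid the following:
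\begin{itemize}[nosep]
\item two disjoint half-trees at the same node;
\item at a face, two half-trees whose intersection is a single midpoint;
\item at the face containing $o$, a half-tree that avoids the identity;
\item at the two nodes of a corner, two half-trees that are disjoint when compared through $\rho$, unless they are the two sides of one edge of $T$ and (A2) and (A3) allow the step across this edge.
\end{itemize}
The first three kinds of clauses are \emph{basic}. A map with monodromy $\rho$ is admissible exactly if it satisfies all clauses. As usual, a clause forbidding two literals is read as saying that each implies the negation of the other.

Let $\Phi$ be a set of clauses containing the basic ones, and let $\psi_0$ satisfy $\Phi$. Call a literal \emph{new} if it is false for $\psi_0$. For a set $\Lambda$ of new literals, let $\cl(\Lambda)$ be the set of literals reachable from $\Lambda$ by implications of $\Phi$ that pass only through new literals.

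\begin{lemma}\label{lem:closure}
Suppose that some map $\psi_1$ satisfies $\Phi$ and $\Lambda$. Then $\psi_1$ satisfies $\cl(\Lambda)$, and switching the literals of $\cl(\Lambda)$ to true turns $\psi_0$ into a map that satisfies $\Phi$. This map can be computed in time polynomial in the sizes of $\rho$, $\psi_0$, and $\psi_1$, without knowing $\psi_1$.
\end{lemma}
\begin{proof}
The first claim is clear. It shows that $|\cl(\Lambda)|$ is at most the sum of the distances in $T$ between $\psi_0(\alpha)$ and $\psi_1(\alpha)$. Suppose that a switched literal implies a literal $\ell$. If $\ell$ is new, it is switched too. Otherwise $\ell$ holds for both $\psi_0$ and $\psi_1$, so it stays true. Hence all clauses of $\Phi$ hold after the switch. The first kind of clause ensures that the true literals at a node again describe one point of $T$.

Apart from the single implication given by a clause of the second kind, a new literal with half-tree $Y$ directly implies only new literals whose defining edge lies on the path between $Y$ and the current value of the same or an adjacent node. So $\cl(\Lambda)$ can be explored by a graph search.
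\end{proof}

\begin{lemma}\label{lem:reference}
Given $\rho$, some admissible map can be computed in polynomial time.
\end{lemma}
\begin{proof}
Start with the map that sends every chosen lift to the identity. It satisfies the basic clauses and violates polynomially many others, say $N$. In any map that satisfies the basic clauses and violates at most $N$ clauses, the two values at a corner are at distance at most $N+1$. So all values are within polynomial distance of the identity.

While a clause is violated, let $\Phi$ consist of the currently satisfied clauses. One of the two literals that would repair the violated clause holds for $\psi$. Lemma~\ref{lem:closure}, applied to this literal, yields a map that violates fewer clauses. We try both literals, abort a search that exceeds the polynomial bound, and keep a result that satisfies the basic clauses and violates fewer clauses than before. After at most $N$ rounds the map is admissible.
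\end{proof}

\subsection{Rerouting the exposed strands}

\begin{proof}[Proof of Proposition~\ref{prop:known}]
By Lemma~\ref{lem:unwind} we may use the notation of this section. Let $\psi_0$ be the map computed from $\rho$ in Lemma~\ref{lem:reference}, and let $\Phi$ be the set of all clauses. A vertex of $J$ is \emph{fixed} if it is a port or a non-hub vertex of a shielded strand. A \emph{site} is a fixed vertex or a face incident with one.

Let $\Lambda$ be the closure of the set of new literals at sites that hold for $\psi$. By Lemma~\ref{lem:closure}, switching $\Lambda$ turns $\psi_0$ into an admissible map $\psi^*$, which agrees with $\psi$ at all sites. Define a code $\kappa^*$ that agrees with $\kappa$ at the corners of hubs and fixed vertices, and is read from $\psi^*$ at all other corners.

\emph{The code $\kappa^*$ is valid.}
Nothing has changed for port stubs or for edges with two fixed ends. Non-stub edges with no fixed end satisfy their constraints because $\psi^*$ is admissible. Let $e$ be a non-stub edge with exactly one fixed end $u$. It is not on a shielded strand, and $\psi^*=\psi$ at $u$ and at the faces next to $e$. So $e$ is idle, entering, or leaving at $u$ in the same way for $\kappa$ as for the values read from $\psi^*$, and its constraint holds.

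It remains to consider the stub of a surface terminal. The faces on the two sides of a lift of this stub are $f$ and $\delta f$, where $\delta$ goes around the hub and $\rho(\delta)$ is left multiplication by some $z\in\Gamma$. We have $\psi(f)^{-1}z\,\psi(f)=i^{\pm1}$, where $i$ is the color of the terminal. The element $\psi^*(f)^{-1}z\,\psi^*(f)$ is conjugate to it and has length at most one by (A2). So the two are equal, and the corners next to the stub keep their values.

The old shielded strands are strands of the solution encoded by $\kappa^*$, and they bound the same zones. Every site is within two corners of a port or of a vertex of $G_0$ on such a strand. A port is two corners away from its hub. By Lemma~\ref{lem:escape}, every site is therefore joined to a vortex hub by a known walk. A terminal hub is one corner away from $R_0$. So it suffices to join every node of $R_0$ to a site by a known walk.

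\emph{Nodes where $\psi^*$ differs from $\psi_0$.}
Write $\Lambda_\alpha$ for the set of literals of $\Lambda$ at $\alpha$. It is nonempty exactly if $\psi^*(\alpha)\neq\psi_0(\alpha)$. Say that $\beta$ \emph{dominates} $\alpha$ if $\Lambda_\alpha\subseteq\cl(\Lambda_\beta)$. This relation is transitive. The half-trees in a nonempty set $\Lambda_\alpha$ are nested, and the smallest one implies the others. It is reached by a sequence of implications from a literal at a site. The nodes of this sequence form a walk in $R_0$ from a site to $\alpha$, and all of them dominate $\alpha$.

Fix an order on the nodes, and let $\alpha_0$ be a node with $\Lambda_{\alpha_0}\ne\emptyset$. While $X=\{\alpha_0,\dots,\alpha_j\}$ contains no site, let $\alpha_{j+1}$ be the first node outside $X$ that is adjacent to $X$ and dominates $\alpha_j$. Such a node exists: take the last node outside $X$ on the walk from a site to $\alpha_j$. The process ends with a connected set $X$ whose last node $b$ is a site and dominates all of $X$. Thus $\Lambda'=\cl(\Lambda_b)$ is contained in $\Lambda$ and agrees with it at every node of $X$.

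Now run the same process with $\Lambda'$ in place of $\Lambda$. It makes the same choices. Indeed, $\alpha_{j+1}$ is still a candidate at step $j$, since $\Lambda'$ and $\Lambda$ agree at $\alpha_j$ and $\alpha_{j+1}$. Every candidate for $\Lambda'$ is a candidate for $\Lambda$, since $\Lambda'\subseteq\Lambda$ and they agree at $\alpha_j$. So $X$ and the values of $\psi^*$ on $X$ can be computed from $\alpha_0$, $b$, $\rho$, and $\psi(b)$.

The site $b$ is within two corners of a fixed vertex $v$ of $G_0$, and $v$ lies outside the rings by Lemmas~\ref{lem:rings}(a) and~\ref{lem:few}. By Lemma~\ref{lem:mono}, $\rho$ and $\psi(b)$ have a short description. Take a path from $\alpha_0$ to $b$ within $X$. The code $\kappa^*$ is read from $\psi^*$ on all its corners except possibly the last, so this path is known.

\emph{The other nodes.}
From any other node, follow a fixed spanning tree of $R_0$ towards a fixed port. Stop at the first node that is a site or at which $\psi^*\ne\psi_0$. On all corners of this walk except the last, $\kappa^*$ is read from $\psi_0$, which is computed from $\rho$. So the walk is known, and the previous case extends it to a site.
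\end{proof}

\section{Retrieving a solution via dynamic programming}\label{sec:dp}

\subsection{Solving framed instances}

\begin{proposition}\label{prop:framed}
A framed instance can be solved in time $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$.
\end{proposition}
\begin{proof}
By trying all advice strings, list candidates for the subgraphs of $R$ that are unions of at most $c$ known walks, together with values on their corners. Here $c=\Oh(1)$ is a sufficiently large constant. Call this list $\mathcal Y$, and include the empty subgraph in it. A \emph{region} of a subgraph $Y$ is a component of $\Sigma\setminus Y$, regarded as a set of faces of $R$. Each region $\Omega$ of a member of $\mathcal Y$ defines a \emph{task}. It consists of $\Omega$ and the values on its \emph{boundary corners}, those with exactly one side in $\Omega$. A task is \emph{solvable} if these values can be extended so that the constraints of all faces in $\Omega$ hold.

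Process the tasks by increasing number of faces. Accept a task with one face if it is solvable, which we check by brute force. Accept a larger task $\Omega$ if some $Y\in\mathcal Y$ contains its boundary corners with the same values and all tasks defined by the regions of $Y$ inside $\Omega$ are already accepted. Answer yes if the task consisting of all faces is accepted. The running time is polynomial in $|\mathcal Y|$ and $n$. Accepted tasks are solvable by induction, so a positive answer is correct by Lemma~\ref{lem:code}.

Now suppose that there is a solution, and take the code from Proposition~\ref{prop:known}. All tasks below carry its values. Let $U$ be the set of vortex hubs. For each node $\alpha$ fix a known walk $Z_\alpha$ from $\alpha$ to $U$, trivial if $\alpha\in U$.

\emph{Cutting the surface into discs.}
The walks formed by $Z_\alpha$, $\alpha\beta$, and $Z_\beta$, over all corners $\alpha\beta$, generate $H_1(\Sigma,U;\mathbb Z_2)$. This space has dimension $\Oh(1)$. Let $Y_0$ be the union of $U$, one corner at $U$, and a basis chosen among these walks. Then $H_1(\Sigma,Y_0;\mathbb Z_2)=0$. So $Y_0$ is connected and, by duality, all its regions are open discs. It suffices to show that their tasks are accepted.

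\emph{Cutting a disc.}
We adapt the tripod argument of Dujmovi\'c et al.~\cite{DJMMUW}. A \emph{tripod} is the union of the boundary of one face of $R$ and at most three known walks. Let $Y$ be a connected union of $Y_0$ and any number of tripods. Let $\Omega$ be a region of $Y$, necessarily a disc. Suppose that its boundary walk splits into at most three intervals of edges, each contained in $Y_0$ or in one of the tripods. Then $\Omega$ is also a region of the union of $Y_0$ and at most three tripods, so it defines a task. We prove that this task is accepted, by induction on the number of faces. For one face this is clear.

Regard $\Omega$ as a closed disc bounded by a cycle. If the cycle has at most two edges, let $Z$ be the boundary of a face that meets the cycle. Otherwise, refine the intervals so that there are exactly three, all nonempty. Label each node on the cycle by the interval of the edge that follows it. Label an inner node $\alpha$ by the label of the first node of $Z_\alpha$ on the cycle. This node exists because $U\subseteq Y_0$. By Sperner's lemma, applied after adding diagonals, some face in $\Omega$ has nodes with all three labels. Let $Z$ consist of the boundary of this face and the walks $Z_\alpha$ of three such nodes, each stopped on reaching the cycle.

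In both cases $Z$ is a connected tripod that meets the cycle. Hence the boundary of each new region consists of an interval in $Z$ and at most one stretch of the cycle between consecutive nodes of $Z$. Such a stretch meets at most two of the old intervals. This is clear for a cycle with at most two edges, and otherwise it holds because $Z$ contains a node of the cycle with each label. So every new region again has at most three intervals. It is smaller than $\Omega$, since the chosen face is a region by itself. By induction all the new tasks are accepted. The union of $Y_0$, the at most three old tripods, and $Z$ belongs to $\mathcal Y$, and so $\Omega$ is accepted.
\end{proof}

\subsection{Wrap-up: proof of Theorem~\ref{thm:main}}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the decomposition of Theorem~\ref{thm:structure}. Assign every edge to the highest node whose bag contains both its ends. Let $G_x$ consist of the vertices and edges in the subtree of $x$. Let $B_x$ consist of the terminals in $G_x$ and the vertices that $V_x$ shares with the parent bag.

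A \emph{pattern} at $x$ is a set of pairs from $B_x$ that forms a union of disjoint paths in which terminals have degree at most one. It is \emph{realizable} if $G_x$ contains geodesics of $G$ that join the pairs and are internally disjoint from each other and from $B_x$. There are $2^{\Oh(k\log k)}$ patterns at each node, and the input is a pattern at the root. We find the realizable patterns from the leaves upwards.

\emph{Removing apices.}
Consider a pattern at $x$ and a hypothetical realization. Guess the set $F$ of its at most $2h$ edges incident with $A_x$. Call a child $y$ \emph{special} if $G_y$ contains an edge of $F$ or a terminal outside $V_x$. Let $B$ consist of $B_x$, $A_x$, the sets $V_x\cap V_y$ for special children $y$, and the ends of the edges of $F$ assigned to $x$. There are $\Oh(k)$ special children, and $|B|=\Oh(k)$. Let $G'$ consist of $V_x$, the edges assigned to $x$, and the graphs $G_y$ of the non-special children, with all edges at $A_x$ removed.

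Cut the realization at $B$. Each resulting subpath is an edge of $F$, or lies in the graph of a special child, or lies in $G'$. Guess the sequence of vertices of $B$ on each path and the location of each subpath. There are $2^{\Oh(k\log k)}$ possibilities. Check that the distances in $G$ add up along each path and that the guessed edges are geodesics. The subpaths in a special child form a pattern there, which we look up.

Merge consecutive subpaths in $G'$ into maximal runs. No run passes through a vertex of $B_x$, because such a vertex is an apex or a terminal. Remove from $G'$ the edges at all vertices of $B$ that lie on no run, and check that the distance between the ends of each run is still the same as in $G$. What remains is an instance of \DSP{} in $G'$ with $\Oh(k)$ pairs, namely the ends of the runs. Any solution to it completes the realization, since the vertices of $B$ inside runs are used by no other part.

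\emph{Framing the instance.}
All its terminals lie in $V_x$. Let $y$ be a non-special child, and put $X_y=(V_x\cap V_y)\setminus A_x$. If $|X_y|\le3$, replace $G_y$ by edges between the vertices of $X_y$. The weight of an edge is the length of a shortest path between its ends in $G'\cap G_y$ that is internally disjoint from $X_y$, and the edge is omitted if there is no such path. These edges are placed alongside the corresponding torso edges in the near-embedding. The replacement preserves distances and solvability. Indeed, any two of these edges share an end, so only one path of a solution can use them. Expanding them turns this path into a shortest walk, which is a path.

If $|X_y|>3$, add $G'\cap G_y$, without the apices, to a piece that contains $X_y$. For each resulting piece $W$, let $\partial W$ be its original vertex set. Then (F1) holds. For (F2), note that a path in $W$ from $u$ to $v$ is a directed path of $D_i$ exactly if $D_i$ has a directed path from $u$ to $v$ and the given path is a geodesic. It is then also a geodesic of $G$. If it is internally disjoint from $\partial W$, then it is an edge or lies in one child. So we can test a request by trying all assignments of its at most $h$ triples to edges and children, and looking up the resulting patterns.

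Proposition~\ref{prop:framed} now solves the instance. There are $2^{\Oh(k\log k)}\cdot n^{\Oh(1)}$ guesses in total, which gives the claimed running time. A solution can be recovered by tracing back the successful choices.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:dag} and~\ref{cor:dich}]
Weight the edges of an acyclic digraph by the differences of positions in a topological order. If $t_i$ is reachable from $s_i$, then the geodesics between them in the underlying graph are exactly the directed paths. This proves Corollary~\ref{cor:dag}.

If $\mathcal C$ excludes no minor, then it contains every graph of maximum degree three, because such a graph is a topological minor of every graph of which it is a minor. \textsc{Disjoint Paths} is $\mathsf W[1]$-hard on acyclic digraphs~\cite{Slivkins}. Replacing every vertex by a binary in-tree, an edge, and a binary out-tree makes the maximum degree three. The same weighting then gives the hardness in Corollary~\ref{cor:dich}. The other half is Theorem~\ref{thm:main}.
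\end{proof}

\section{Conclusion}

The running time known for \DSP{} on planar graphs holds on every proper minor-closed class, and no other class closed under topological minors admits a fixed-parameter algorithm unless $\mathsf{FPT}=\mathsf W[1]$. The exponent of $n$ in our algorithm depends on the excluded minor, and we do not know whether this can be avoided.

Two extensions remain out of reach of our proof. The first is to minimize the total length of the paths on minor-free graphs. Our rerouting of the exposed strands relies on all routes in $D_i$ being equally good. The second is to allow minor-free digraphs with cycles. There, two geodesics can meet many times in opposite orders without being interchangeable, and Lemma~\ref{lem:escape} no longer applies.

\end{document}
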